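\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bW}{\overline W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{$L^2$ stability of hydraulic shock profiles among entropy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

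\begin{document}

\begin{abstract}
We prove nonlinear $L^2\to L^2$ asymptotic orbital stability of all hydraulic shock
profiles of the inviscid Saint-Venant equations with Froude number $F<2$: smooth,
discontinuous, or degenerate. Perturbations need only be bounded and small in $L^2$;
they may contain large shocks and dry regions. For perturbations small also in $L^1$,
we obtain the rate $t^{-1/4}$, and convergence of the phase at a rate set by the tail of
the data. This removes the regularity, compatibility, and nondegeneracy hypotheses of
Yang and Zumbrun, and improves their phase estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}
In this paper we show that hydraulic shock profiles remain asymptotically stable when
the perturbation has no regularity and is small only in the mean. The proof rests on an
explicit Lyapunov functional made of entropies and of nonlocal terms bilinear in entropies.
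It requires no spectral hypothesis and does not differentiate the solution.

We consider the Saint-Venant equations of flow down an incline,
\be\label{sv}
h_t+q_x=0,\qquad q_t+\Big(\frac{q^2}{h}+\frac{h^2}{2F^2}\Big)_x=r:=h-|u|u,
\ee
for the height $h\ge0$ and discharge $q=hu$. We abbreviate them as $w_t+f(w)_x=re_2$,
with $w=(h,q)$ and $e_2=(0,1)$. The characteristic speeds are $u\mp s$, where $s:=\sqrt h/F$,
and the equilibria are the states $u=\sqrt h$. Throughout, $0<F<2$, so that equilibria are
stable. The traveling waves joining them are as follows.

\begin{proposition}[{\cite[Prop.~1.1 and \S2]{YZ}}]\label{p:prof}
Let $H_L>H_R>0$, with corresponding equilibria $W_L,W_R$, and set
$$
\kappa:=\frac{H_R+\sqrt{H_LH_R}}{H_L}\in(0,2),\qquad q_0:=\frac{H_R^{3/2}}{\kappa},\qquad
c:=\frac{(1+\kappa)q_0}{H_R}.
$$
There is a traveling wave $\bW(x-ct)$, $\bW=(H,Q)$, from $W_L$ to $W_R$, with $H$ nonincreasing
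and $Q=cH-q_0>0$. If $F<\kappa$ it is \emph{smooth}. If $F\ge\kappa$ it is smooth on
$(-\infty,0]$, with $H'(0^-)<0$, and equals $W_R$ on $(0,\infty)$. For $F=\kappa$ it is
\emph{degenerate}: it is continuous, and $c=(u+s)(W_R)$. For $F>\kappa$ it is
\emph{discontinuous}, with a Lax $2$-shock (the subshock) from $W_*:=\bW(0^-)$ to $W_R$.
\end{proposition}

We work in the region
\be\label{K}
\cK:=\{(h,u):\ h\ge0,\quad (F-2)M\le u-2s,\quad u+2s\le(F+2)M\},
\ee
where $M$ is any number large enough that $\cK$ contains the profile, and we also write
$w\in\cK$. As $F<2$, every bounded set of states $(h,u)$ lies in such a region.
The weak entropy pairs of the homogeneous system are \cite{LPT}
\be\label{weak}
\eta_\psi=h\int\psi(u+2sp)\,d\nu(p),\qquad j_\psi=h\int(u+sp)\,\psi(u+2sp)\,d\nu(p),
\ee
where $d\nu=\frac2\pi\sqrt{1-p^2}\,dp$ on $[-1,1]$. The generator $\psi(\zeta)=\zeta^2/2$ gives
the energy, and in general $\partial_q\eta_\psi=\int\psi'(u+2sp)\,d\nu$.

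\begin{definition}\label{d:sol}
An \emph{entropy solution} is a measurable $w:\R\times[0,\infty)\to\cK$ such that
\be\label{ent}
\partial_t\eta_\psi+\partial_xj_\psi\le r\,\partial_q\eta_\psi
\ee
in distributions, with initial value $\eta_\psi(w_0)$, for all convex $\psi\in C^1$. On the
dry set $\{h=0\}$, where $w$ does not determine $u$, the righthand side is averaged against a
measurable family of probability measures on $\{u:(0,u)\in\cK\}$, independent of $\psi$.
\end{definition}

Affine $\psi$ give \eqref{sv}. The last clause, which includes the usual convention $u=0$,
accommodates the discontinuity of the friction term at $h=0$. Our pointwise estimates hold on
all of $\cK$ and are preserved by this averaging, which we therefore leave implicit.
Solutions are taken weakly continuous in $t$.

\subsection{Main results}
Yang and Zumbrun \cite[Thm.~1.2]{YZ} proved that discontinuous profiles are stable under
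perturbations small in $H^2\cap L^1$ and supported away from the subshock; smooth profiles are
covered by \cite{MZ}. The spectral hypothesis of both works was verified in \cite{SYZ}.
Faye, Rodrigues, Yang, and Zumbrun \cite{FRYZ} obtained exponential decay in exponentially
weighted Sobolev spaces, also for certain $F\ge2$, and B\"arlin \cite{B} has proved damping
estimates for nonlocalized perturbations small in $C^1$. These results concern
noncharacteristic waves, and solutions in which no new shock appears. For weak solutions with
strong traces, Krupa \cite{K} proved $L^2$ stability of piecewise smooth solutions of balance
laws, with a constant growing exponentially in time. Our main result gives uniform stability,
and decay, for weak solutions.

\begin{theorem}\label{main}
Let $\bW$ be any of the profiles of Proposition \ref{p:prof}. There are $\eps_0,C,\theta>0$,
depending only on $\bW$, $F$, and $M$, with the following property. Let $w_0=\bW+v_0$ be
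measurable with values in $\cK$, and $|v_0|_{L^2}\le\eps_0$. Then there are a global entropy
solution $w$ with data $w_0$ and a Lipschitz phase $\xi$, $\xi(0)=0$, such that for all $t\ge0$
\be\label{main1}
|w(\cdot,t)-\bW(\cdot-ct-\xi(t))|_{L^2}+|\dot\xi|_{L^2(t,\infty)}
\le C|v_0|_{L^2(|x|\ge\theta t)}+Ce^{-\theta t}|v_0|_{L^2}.
\ee
If also $|v_0|_{L^1}\le\eps_0$, then, with $\xi_\infty:=(H_L-H_R)^{-1}\int(h_0-H)\,dx$,
\be\label{main2}
|w(\cdot,t)-\bW(\cdot-ct-\xi(t))|_{L^2}\le C(1+t)^{-1/4}\tau(t),\qquad
|\xi(t)-\xi_\infty|\le C\tau(t),
\ee
where
$$
\tau(t):=|v_0|_{L^1(|x|\ge\theta t)}+(1+t)^{-1/4}|v_0|_{L^2(|x|\ge\theta t)}
+e^{-\theta t}|v_0|_{L^1\cap L^2}.
$$
If $\bW$ is smooth or degenerate, these conclusions hold for \emph{every} entropy solution with
data $w_0$. If $\bW$ is discontinuous, they hold for every one that has a front in the sense of
Definition \ref{d:front}, and in particular for every one with the strong trace property.
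\end{theorem}

The \emph{strong trace property} \cite{LV} means that along each Lipschitz curve $X$ there are
$w^\pm(t)$ such that $\operatorname{ess\,sup}_{0<y<1/k}|w(X(t)\pm y,t)-w^\pm(t)|\to0$ in
$L^1_{loc}(dt)$ as $k\to\infty$. It holds if $w(\cdot,t)\in BV_{loc}$ for a.e.\ $t$.
The existence assertion of the theorem involves no such assumption.

\begin{remark}
The subshock of the solution constructed in \cite{YZ} is a front, so that \eqref{main2} applies
to its location. This removes the term $C\eps(1+t)^{-1/4+\upsilon}$ from the phase estimate of
\cite[Thm.~1.2]{YZ}, leaving only tails and an exponentially small error. For small data with
$|v_0(x)|\le C(1+|x|)^{-a}$ we get the rate $t^{1-a}$ for every $a>1$. In \cite{YZ} this
rate is proved for $a<5/4$ and predicted for $a\le3/2$.
\end{remark}

\subsection{Discussion and open problems}
Incompatible data and perturbations containing shocks are posed as open problems in
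\cite[\S1.2]{YZ}. The degenerate profile is excluded there, and waves with characteristic points
are listed as open in \cite[\S1.2]{FRYZ}. To our knowledge Theorem \ref{main} is the first
stability result for this profile.

The proof draws on several known ideas. We use the relative entropy method of Dafermos and
DiPerna \cite{Da,Di}. At the subshock we use the shifts and weights of Leger--Vasseur and
Kang--Vasseur \cite{LV,KV}, retaining the dissipation due to the shift as in \cite{K}. The
quadratic part of the functional is a weighted diagonal energy, as in \cite{Go,Sa,BC}, written
in the form of a general relative entropy \cite{MMP}. Its dissipativity comes down to the
positivity of a cubic polynomial already found in \cite{SYZ}. Far from the wave we need an entropy
compatible with relaxation in the sense of \cite{CLL}, and we find one explicitly.

There are two main new points. First, we realize the linear weights by a family of convex
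entropies, depending on position, that is dissipative along the entire shock curve. Second, we
control the cubic errors, which are not small pointwise, by interaction functionals of
Varadhan--Tartar type (see \cite{GP}) formed from just four entropies. This takes the place of
Sobolev embedding.

We do not prove uniqueness of entropy solutions. Nor do we obtain for rough data the sharp
$L^p$ rates, $p>2$, that \cite{YZ} gives for $H^2$ data. We do not know whether every entropy
solution has a front; the traces recently constructed away from vacuum by Talamini \cite{T} are
weaker than those used in Lemma \ref{l:trace}.

\section{Profiles and entropies}\label{s:prelim}
Below, $C$ and $\theta$ are positive constants that may change from line to line, and
$A\simeq B$ means $\theta B\le A\le CB$. We fix a smooth nondecreasing function $\vartheta$,
equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

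\subsection{The linearized equations}
Let $W_-=W_L$, $W_+=W_R$, $N=H_L-H_R$, and
$$
U=Q/H,\quad S=\sqrt H/F,\quad P=c-U=q_0/H,\quad\lambda_1=-P-S,\quad\lambda_2=S-P.
$$
Let $I=\R$ in the smooth case and $I=(-\infty,0)$ otherwise. By \cite[\S2]{YZ}, on $I$ we have
$H'<0$, $\lambda_2>0$, and
\be\label{ode}
(S^2-P^2)H'=\bar r:=H-U^2 .
\ee
At an infinite end of $I$, $|H'|\simeq|H-H_\pm|\simeq e^{-\gamma_\pm|y|}$, with $\gamma_\pm>0$,
and higher derivatives are $O(|H'|)$. We fix $0<\gamma_0\le\min(\gamma_\pm,\frac12)$. In the
degenerate case $\lambda_2$ has a simple zero at $0^-$. In the discontinuous case
$\lambda_2(0^-)>0$, $H_R<H_*<H_L$, and $H_*H_R(H_*+H_R)=2F^2q_0^2$. The relative equilibrium
speeds $c_\pm:=\frac32\sqrt{H_\pm}-c$ satisfy $c_+<0<c_-$.

Write a perturbation as $v=z_1(1,U-S)+z_2(1,U+S)$. In the frame of the wave, the linearization
of \eqref{sv} is
$$
\partial_tz_1+(\lambda_1z_1)_y=-\alpha z_1+\beta z_2,\qquad
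\partial_tz_2+(\lambda_2z_2)_y=\alpha z_1-\beta z_2,
$$
where
$$
2S\alpha=\frac{2US}H+1-\lambda_1\lambda_1',\qquad 2S\beta=\frac{2US}H-1+\lambda_2\lambda_2' .
$$
At $W_\pm$, $(\alpha,\beta)$ is a positive multiple of $(2+F,2-F)$. Given positive weights
$\rho=(\rho_1,\rho_2)(y)$, put $|\rho|=\rho_1+\rho_2$ and $g_i=z_i/\rho_i$. Solutions of the
linearized equations satisfy
\be\label{linid}
\partial_t\sum_i z_i^2/\rho_i+\partial_y\sum_i\lambda_iz_i^2/\rho_i=-\cQ_\rho(g),
\ee
where
$$
\cQ_\rho(g):=(\alpha\rho_1+\beta\rho_2)(g_1-g_2)^2
+\big((\lambda_1\rho_1)'+\alpha\rho_1-\beta\rho_2\big)g_1^2
+\big((\lambda_2\rho_2)'-\alpha\rho_1+\beta\rho_2\big)g_2^2 .
$$
For fixed $g$, this expression is \emph{linear in $\rho$}. A natural choice of weight is the
stationary solution $-\bW'$, whose components are
$\bar\rho=\frac{|H'|}{2S}(\lambda_2,-\lambda_1)$.

\begin{lemma}[cf.\ \cite{SYZ}]\label{l:pos}
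On $I$, $\cQ_{\bar\rho}(g)\ge\theta|H'|(g_1-g_2)^2$.
\end{lemma}

\begin{proof}
The last two terms of $\cQ_{\bar\rho}$ vanish. Using \eqref{ode} and
$\lambda_1'+\lambda_2'=2PH'/H$, we find
$$
\alpha\bar\rho_1+\beta\bar\rho_2=\frac{|H'|\,U\,(2S^2-PU)}{2S^2H}.
$$
With $Y=H/H_R$, the inequality $2S^2>PU$ reads $2\kappa^2Y^3/F^2>(1+\kappa)Y-1$. On the closure
of $H(I)$ we have $Y(Y+1)\ge2F^2/\kappa^2$. Indeed, either $F\le\kappa$ and $Y\ge1$, or else
equality holds at $H_*$. Hence
$$
2\kappa^2Y^3/F^2\ge\frac{4Y^2}{Y+1}\ge3Y-1>(1+\kappa)Y-1,
$$
and the lemma follows by compactness.
\end{proof}

\subsection{Weak entropies}
\begin{lemma}\label{l:hess}
Let $\psi\in C^{1,1}$, $h>0$, and $v=z_1(1,u-s)+z_2(1,u+s)$. Then
$$
d^2\eta_\psi(w)(v,v)=a_1z_1^2+a_2z_2^2,\qquad
a_{1,2}=a_{1,2}[\psi](w):=\frac2{F^2}\int\psi''(u+2sp)(1\mp p)\,d\nu .
$$
For $\psi''=e^{A+B\zeta}$, the ratio $a_1/a_2$ is a decreasing function of $Bs$, equal to $1$ at
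$0$, and $(A,B)\mapsto(a_1,a_2)$ is a diffeomorphism of $\R^2$ onto $(0,\infty)^2$.
\end{lemma}

\begin{proof}
We have $v_1=z_1+z_2$ and $v_2-uv_1=s(z_2-z_1)$. Differentiating \eqref{weak} gives
$$
h\,d^2\eta_\psi(v,v)=\int\big(\psi''\,(v_2-uv_1+spv_1)^2+\tfrac32\psi'\,sp\,v_1^2\big)\,d\nu,
$$
and $\int\psi'p\,d\nu=\frac{2s}3\int\psi''(1-p^2)\,d\nu$ yields the formula. In the exponential
case $a_1/a_2=(1-\bar p)/(1+\bar p)$, where $\bar p$ is the mean of the probability measure
proportional to $e^{2Bsp}d\nu$. As a function of $Bs$, $\bar p$ has positive derivative and
range $(-1,1)$.
\end{proof}

Define the relative pair by
$$
\eta(w|\bar w)=\eta(w)-\eta(\bar w)-d\eta(\bar w)(w-\bar w),\qquad
j(w|\bar w)=j(w)-j(\bar w)-d\eta(\bar w)(f(w)-f(\bar w)).
$$
For $w\in\cK$ and $\bar w$ on the profile, both are $O(|\psi|_{C^{1,1}}|w-\bar w|^2)$. By
Lemma \ref{l:hess}, $\eta_\psi(w|\bar w)\ge\theta(\inf\psi'')|w-\bar w|^2$ for convex $\psi$.
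Here and below, $\zeta$ ranges over $[(F-2)M,(F+2)M]$. Note that a Taylor bound
$O(|w-\bar w|^k)$ extends to all of $\cK$ as soon as the quantity in question is bounded there.
The functions $r$, $df$, and $d\eta_\psi$ are bounded on $\cK$.

Because $0<F<2$, we may define
$$
\psi_*(\zeta):=\tfrac12(\zeta_+^2+\Gamma\zeta_-^2),\qquad
\Gamma:=\int(F+2p)_+\,d\nu\Big/\int(F+2p)_-\,d\nu\in(1,\infty).
$$
Let $(\eta_*,j_*)$ be the associated pair. By Lemma \ref{l:hess}, $\eta_*$ is $C^3$ for $h>0$
and smooth near equilibria. For small $\gamma\in(0,\gamma_0/2)$, set
$$
\rho^*_i(y):=e^{-\gamma|y|}\big/a_i[\psi_*](\bW(y)),\qquad v:=w-\bW(y),\qquad
\tilde r:=r(w)-r(\bW(y)).
$$

\begin{lemma}\label{l:far}
For $w\in\cK$ and $\pm y$ large,
\begin{gather}
\tilde r\,\partial_q\eta_*(w|\bW)\le-\theta\tilde r^2+Ce^{-\gamma_0|y|}|v|^2,\label{far1}\\
\pm(j_*-c\eta_*)(w|\bW)\le-\theta|v|^2+C(\tilde r^2+|v|^3).\label{far2}
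\end{gather}
If $\gamma$ is small, then for $|y|$ large, and wherever $\bW\equiv W_\pm$,
\be\label{far3}
\cQ_{\rho^*}(g)\ge\theta|\rho^*|\big((g_1-g_2)^2+\gamma g_2^2\big).
\ee
\end{lemma}

\begin{proof}
Let $\varrho=u-\sqrt h$. By the choice of $\Gamma$, $\partial_q\eta_*$ vanishes for $\varrho=0$,
and its $u$-derivative lies in $[1,\Gamma]$. Thus $\partial_q\eta_*=k_1\varrho$ and
$r=-k_2\varrho$, where $1\le k_1\le\Gamma$, $0\le k_2\le C$, and $k_1,k_2$ are smooth near
$W_\pm$. With $\bar\varrho=\varrho(\bW)=O(e^{-\gamma_0|y|})$, it follows that
$$
\partial_q\eta_*(w|\bW)=k_1(\varrho-\bar\varrho)+O(|\bar\varrho||v|),\qquad
\tilde r=-k_2(\varrho-\bar\varrho)+O(|\bar\varrho||v|).
$$
This gives \eqref{far1}.

At $W_\pm$, the tangent $\ker dr$ to the equilibrium curve is spanned by $z=(2-F,2+F)$, for which
$\sum\lambda_iz_i=4c_\pm$. Since $\partial_q\eta_*=0$ on that curve, the tangent is
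$d^2\eta_*$-orthogonal to $e_2$; that is, $a_1(2-F)=a_2(2+F)$. So the quadratic part
$\frac12\sum a_i\lambda_iz_i^2$ of $j_*-c\eta_*$ has the sign of $c_\pm$ on $\ker dr$, which gives
\eqref{far2}. Likewise, the limit of $\cQ_{\rho^*}/|\rho^*|$ at $\pm\infty$ is a positive multiple
of $(g_1-g_2)^2$, plus $\gamma$ times a form equal to $|c_\pm|g_2^2$ on $g_1=g_2$. This gives
\eqref{far3}.
\end{proof}

\section{Fronts and perturbation equations}\label{s:front}

\subsection{Boundary dissipativity}
In this subsection and the next, $\bW$ is discontinuous. We will choose constants with
$$
(u+s)(W_R)<\sigma_0<c,\qquad \sigma_1>(F+2)M,\qquad
u+s<\sigma_0\ \text{ on }\{|w-W_R|\le d_0\},\qquad 0<d_0<H_R.
$$
Let $V(w)=\sigma_0+(\sigma_1-\sigma_0)\min(1,|w-W_R|/d_0)$. Let $\cG$ be the set of triples
$(w^-,w^+,\sigma)$, $w^\pm\in\cK$, such that either
\begin{itemize}
\item[(i)] $w^-=w^+$ and $\sigma=V(w^+)$, or
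\item[(ii)] $(w^-,w^+,\sigma)$ is a Lax $2$-shock with $|w^+-W_R|\le d_0$ and $\sigma\ge\sigma_0$.
\end{itemize}
In (ii), $w^-$ is a continuous function of $(w^+,\sigma)$, so $\cG$ is compact. Put
$v^-=w^--W_*$ and $v^+=w^+-W_R$. Let $\psi^\flat$ be the exponential generator with
$a_i[\psi^\flat](W_*)=1/\bar\rho_i(0^-)$, and let $\psi^\sharp=(\zeta-(u+2s)(W_*))_+^4$.

\begin{lemma}\label{l:bdry}
There are $k_\sharp,\sigma_0,d_0,\sigma_1$ such that, with
$\psi=\psi^\flat+k_\sharp\psi^\sharp$, on $\cG$ we have
\begin{align}
(\sigma\eta_*-j_*)(w^+|W_R)&\ge\theta|v^+|^2,\label{b1}\\
(j_\psi-\sigma\eta_\psi)(w^-|W_*)&\ge\theta(|v^-|^2+|\sigma-c|^2)-C|v^+|^2.\label{b2}
\end{align}
\end{lemma}

\begin{proof}
({\it The shock curve.}) For $\sigma\ge\sigma_R:=(u+s)(W_R)$, let $w(\sigma)$ be the left state of
the $2$-shock with speed $\sigma$ and right state $W_R$. Then $w(\sigma_R)=W_R$, $w(c)=W_*$, and
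$h,u$ increase with $\sigma$. The Mach number $\mathsf m=(\sigma-u)/s$ satisfies
$\mathsf m^2=H_R(h+H_R)/(2h^2)$, so it decreases from $1$. Set
$\Phi_\psi(\sigma)=(j_\psi-\sigma\eta_\psi)(w(\sigma)|W_*)$. From $(df-\sigma)w'=w-W_R$ we get the
classical identity (cf.\ \cite{Di,LV})
$$
\Phi_\psi'=\eta_\psi(W_R|w(\sigma))-\eta_\psi(W_R|W_*),
$$
and $\Phi_\psi(c)=\Phi_\psi'(c)=0$. The characteristic components of $w-W_R=(h-H_R)(1,\sigma)$ at
$w$ are $\frac12(h-H_R)(1\mp\mathsf m)$. Therefore
$$
\Phi_\psi''=d^2\eta_\psi(w)(w',w-W_R)=\frac{(h-H_R)^2}{4s}
\Big(a_2\frac{(1+\mathsf m)^2}{1-\mathsf m}-a_1\frac{(1-\mathsf m)^2}{1+\mathsf m}\Big).
$$
This is positive when $a_1/a_2<((1+\mathsf m)/(1-\mathsf m))^3$.

For $\psi^\flat$ and $\sigma=c$ we have $a_1/a_2=(1+\mathsf m)/(1-\mathsf m)>1$, so $B<0$ in
Lemma \ref{l:hess}. As $\sigma$ decreases from $c$, the ratio $a_1/a_2$ therefore decreases, while
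$\mathsf m$ increases. Thus $\Phi_{\psi^\flat}''>0$ on $(\sigma_R,c']$ for some $c'>c$. Next,
$\Phi_{\psi^\sharp}=0$ for $\sigma\le c$. For $\sigma>c$ we have
$\Phi_{\psi^\sharp}'=\eta_{\psi^\sharp}(W_R|w(\sigma))>0$, since the Hessian at $w(\sigma)$ is then
definite. So for $k_\sharp$ large,
\be\label{Phi}
\Phi_\psi(\sigma)\ge\theta(\sigma-c)^2\quad\text{on }[\sigma_R,(F+2)M].
\ee

({\it Choice of constants.}) As $\Phi_\psi(\sigma_R)>0$, we may take $\sigma_0$ so close to
$\sigma_R$ that
\be\label{sig0}
(j_\psi-\sigma_0\eta_\psi)(W_R|W_*)>0 .
\ee
Since $\sigma_0$ exceeds both characteristic speeds at $W_R$, Taylor's formula gives \eqref{b1} for
$\sigma\ge\sigma_0$ and $|v^+|\le d_0$, if $d_0$ is small. For $|v^+|>d_0$ we have
$\sigma=\sigma_1$, and \eqref{b1} holds if $\sigma_1$ is large.

Near the triple $(W_*,W_R,c)$, the implicit function theorem gives $w^-=w(\sigma)+O(|v^+|)$. The
lefthand side of \eqref{b2} is then $\Phi_\psi(\sigma)+O(|v^+||\sigma-c|+|v^+|^2)$, and \eqref{b2}
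follows from \eqref{Phi}. At all other points of $\cG$ with $v^+=0$, the lefthand side is positive
by \eqref{Phi} and \eqref{sig0}. Compactness now gives \eqref{b2} on $\cG$ for $C$ large.
\end{proof}

\subsection{Fronts}
The next definition is designed to pass to weak limits.

\begin{definition}\label{d:front}
A \emph{front} of an entropy solution is a Lipschitz curve $X$, $X(0)=0$, together with a
measurable family of probability measures on $\cG$, indexed by $t$ and denoted
$\langle\cdot\rangle$, such that $\dot X=\langle\sigma\rangle$ and, for all convex $\psi\in C^1$,
\be\label{side}
\partial_t(1_\pm\eta_\psi)+\partial_x(1_\pm j_\psi)\le1_\pm r\,\partial_q\eta_\psi
\pm\big\langle(j_\psi-\sigma\eta_\psi)(w^\pm)\big\rangle\,\delta_{x=X(t)} .
\ee
Here $1_\pm$ is the indicator of $\{\pm(x-X(t))>0\}$, and initial values are understood as in
\eqref{ent}.
\end{definition}

\begin{lemma}\label{l:trace}
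An entropy solution with the strong trace property has a front.
\end{lemma}

\begin{proof}
Following \cite{LV}, solve $\dot X_k=k\int_0^{1/k}V(w(X_k+y,t))\,dy$, $X_k(0)=0$, and let $X$ be a
locally uniform subsequential limit, with traces $w^\pm$. The distance from $\dot X_k$ to the
interval with endpoints $V(w^\pm)$ tends to zero in $L^1_{loc}$, so $\dot X$ lies in this interval
a.e. Testing \eqref{ent} with cutoffs in $x-X(t)$ gives \eqref{side} with the Dirac mass at
$(w^-,w^+,\dot X)$. It also shows that this triple is a Lax shock for a.e.\ $t$ with $w^-\ne w^+$.
In that case $\sigma_0\le\dot X<(u+s)(w^-)<\sigma_1$. Hence $V(w^-)=\sigma_1$, so
$V(w^+)<\sigma_1$ and $|v^+|<d_0$. Then $\dot X>(u+s)(w^+)$, so the shock is a $2$-shock. In
either case the triple lies in $\cG$.
\end{proof}

\subsection{Perturbation equations}
Until Section \ref{s:exist}, $w$ is an entropy solution, with a front if $\bW$ is discontinuous.
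In that case we set
$$
\xi=X-ct,\qquad b^2=\big\langle|\sigma-c|^2+|v^-|^2+|v^+|^2\big\rangle,\qquad
b_+^2=\big\langle|v^+|^2\big\rangle .
$$
If $\bW$ is continuous, $\xi$ will be defined by \eqref{shift}, $b:=|\dot\xi|$, and all boundary
terms below are absent. In both cases $|\dot\xi|\le b\le C$. In the coordinate $y=x-ct-\xi(t)$, the
perturbation $v=w-\bW(y)$ satisfies
\be\label{veq}
v_t+\big(f(w)-f(\bW)-(c+\dot\xi)v\big)_y=\tilde re_2+\dot\xi\,\partial_y\bW
\ee
in distributions on the whole line. We write $n=v_1$ and $m=v_2-cv_1$.

We use generators $\psi(\zeta;y)$ that are continuous in $y$ except at a subshock. They are sums of
a piecewise smooth multiple of $\psi_*$ and a function that is piecewise (in $y$) jointly $C^3$,
with uniform bounds. Set
$$
\cH(y,w)=\eta_{\psi(\cdot;y)}(w|\bW(y)),\qquad \cJ(y,w)=j_{\psi(\cdot;y)}(w|\bW(y))-c\cH,\qquad
\cP=\cJ_y+r\,\partial_q\cH,
$$
where the subscript $y$ on $\cH,\cJ$ denotes the derivative at fixed $w$. Let $\mu\ge0$ be the
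defect measure in \eqref{ent} for $\psi=\zeta^2/2$, or, when there is a front, the sum of the two
defect measures in \eqref{side}.

\begin{lemma}\label{l:id}
There holds
\be\label{id}
\partial_t\cH+\partial_y(\cJ-\dot\xi\cH)=\cP-\dot\xi\cH_y+\mathcal B\,\delta_{y=0}-\mu_\psi,
\ee
where $(\inf\psi'')\mu\le\mu_\psi\le(\sup\psi'')\mu$, and
$\mathcal B=\langle[\cJ-(\sigma-c)\cH]\rangle$, the bracket denoting the value at $(0^+,w^+)$ minus
that at $(0^-,w^-)$. Moreover,
\be\label{taylor}
\cP=O(|v|^2),\qquad \cH_y=-d^2\eta_\psi(\bW)(\bW',v)+O(|v|^2).
\ee
If $a_i[\psi](\bW)=1/\rho_i$, then $\cP=-\frac12\cQ_\rho(g)+o(|v|^2)$ as $v\to0$, locally uniformly
in $y$. If $\psi=\psi_*$, then $\cP=\tilde r\,\partial_q\cH+O(|H'||v|^2)$, and the error in $\cH_y$
is $O(|H'||v|^2)$.
\end{lemma}

\begin{proof}
The defect measures are linear in $\psi$ and nonnegative for convex $\psi$, which gives the bounds
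on $\mu_\psi$. For fixed $y$, $(\cH,\cJ+c\cH)$ is a weak entropy pair plus constants. If the
generator and the constants are piecewise linear in $y$, then \eqref{id} follows on multiplying
\eqref{ent} or \eqref{side} by hat functions of $y$ and summing. The general case follows by
piecewise linear interpolation.

Let $\tilde\cJ(y,v)=\cJ(y,\bW+v)$. Using $d_w\cJ=d_w\cH\,(df-c)$ and the profile equation,
$$
\cP=\partial_y\tilde\cJ+d_w\cH\cdot\big(\tilde re_2-(df(w)-df(\bW))\bW'\big).
$$
Put $\mathsf B=d^2\eta_\psi(\bW)$ and $\mathsf A=df(\bW)-c$. The quadratic part of $\cP$ is
$\frac12v\cdot(\mathsf{BA})'v+\mathsf Bv\cdot(e_2\,dr(\bW)-\mathsf A')v$. This is the production of
$\frac12v\cdot\mathsf Bv$ under the linearized equations, so it equals $-\frac12\cQ_\rho$ by
\eqref{linid}. The remaining assertions follow from Taylor's formula; for $\psi=\psi_*$, note that
$y$ enters only through $\bW$.
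\end{proof}

Differential inequalities below are meant in the sense of measures on $t\ge0$, starting from the
value given by $w_0$.

\section{Construction of the Lyapunov functional}\label{s:lyap}

\subsection{Weights}
We first perturb $\bar\rho$ so that it also damps the direction $g_1=g_2$. If $\bW$ is
discontinuous, set $\chi=0$ and $J=\emptyset$. Otherwise fix $0\le\chi\in C_c^\infty(I)$ with
\be\label{chi}
\int\chi|H'|=N,\qquad\int_I(\chi-1)^2|H'|\le N/16,
\ee
and a compact interval $J\subset I$ whose interior contains its support.

\begin{lemma}\label{l:weights}
Fix $\gamma$ small. For $\delta>0$ small, and then $k$ large, there is a positive piecewise smooth
weight $\rho$ on $\R$, continuous except at a subshock, with the following properties. The constants
$\theta,C$ are independent of $\delta,k$.
\begin{itemize}
\item[(a)] $\rho=\rho^*/k_\pm$ for $\pm y$ large, with constants $k_\pm>0$. In the discontinuous
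case $\rho=\rho^*/k$ on $y>0$.
\item[(b)] On $I$, $\cQ_\rho(g)\ge|\rho|\big(\theta(g_1-g_2)^2+\delta(1-\chi-C\delta)g_2^2\big)$.
Outside $I$, $\cQ_\rho/|\rho|$ is positive definite, uniformly in $y$.
\item[(c)] $|H'|\le2|\rho|$ and $\int_I|\rho-\bar\rho|^2/|\rho|\le C\delta^2$. On $J$, and at $0^-$
in the discontinuous case, $|\rho-\bar\rho|\le C\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
On $I$ let $\Theta(y)=\int_{-\infty}^y(1-\chi)|H'|$. Near the left end $\Theta=H_L-H$. For continuous
profiles, $\Theta=H_R-H$ near the right end. Hence $\Theta/\lambda_2=O(|H'|)$ in all three cases, and
this quotient is smooth up to a finite endpoint. Set
$$
\rho^\delta:=\bar\rho+\big(\delta^2|H'|,\ \delta\Theta/\lambda_2\big).
$$
Since $\cQ_{(0,\Theta/\lambda_2)}(g)=\Theta'g_2^2+2\beta(\Theta/\lambda_2)g_2(g_2-g_1)$,
Lemma \ref{l:pos} and Young's inequality give the inequality in (b) for $\rho^\delta$. By
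\eqref{far3} it holds also for $\rho^*$ when $|y|$ is large and $\delta\ll\gamma$.

At each infinite end of $I$, put
$$
\rho=\vartheta(3l+1-|y|)\,\rho^\delta+\vartheta(|y|-l)\,e^{-2(\gamma_\pm-\gamma)l}\rho^*,
$$
and put $\rho=\rho^\delta$ on the rest of $I$. Where a cutoff varies, the weight it multiplies is
$O(e^{-(\gamma_\pm-\gamma)l})|\rho|$. By linearity in $\rho$, the inequality in (b) persists for $l$
large. Also $\int_{I\cap\{|y|\ge l\}}|\rho|\to0$ as $l\to\infty$, and the second term exceeds $|H'|$
for $|y|\ge3l$. This gives (c).

It remains to define $\rho$ on $y>0$ for nonsmooth profiles. In the discontinuous case take
$\rho^*/k$ and use \eqref{far3}. In the degenerate case $\lambda_2=0$ on $y>0$, and in terms of
$a_i=1/\rho_i$,
$$
\cQ_\rho=2Sa_1'z_1^2+2(a_1z_1-a_2z_2)(\alpha z_1-\beta z_2).
$$
Since $\beta>0$, this is definite if $a$ stays in a compact subset of $(0,\infty)^2$ and $a_1'$ is
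large. Take $k$ with $k/\rho_1^*(0)>1/\rho_1(0^-)$, set $\rho=\rho^*/k$ for $y\ge y_1$, and
interpolate $a$ linearly on $[0,y_1]$, with $y_1$ small.
\end{proof}

We now choose $\psi(\zeta;y)$, with $\psi''\simeq1$, such that
\be\label{real}
e^{\gamma|y|}\,a_i[\psi(\cdot;y)](\bW(y))=1/\rho_i(y).
\ee
For bounded $y$ take the exponential generator of Lemma \ref{l:hess}, and for $\pm y$ large take
$k_\pm\psi_*$. As \eqref{real} is linear in $\psi$, the two can be joined by a partition of unity in
$y$. In the discontinuous case take $k\psi_*$ on all of $y>0$, and on $y<0$ add
$k_\sharp\vartheta(y+2)(\zeta-U-2S)_+^4$, which does not affect \eqref{real}. From now on
$\cH,\cJ,\cP,\mathcal B$ refer to this family, so that $\cH\simeq|v|^2$. In the discontinuous case,
$\psi''(\cdot;0^-)$ is within $O(\delta)$ of $(\psi^\flat+k_\sharp\psi^\sharp)''$. So
Lemma \ref{l:bdry} gives, with constants independent of small $\delta$ and large $k$,
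\be\label{Bneg}
\mathcal B\le-\theta b^2-\theta k\,b_+^2 .
\ee

\subsection{The nonlocal correction}
For $L$ large let $I_L=I\cap[-L,L]$, and define the linear functional
$\ell=\ell(v):=\int_{I_L}\bar\rho\cdot g\,dy$. If $\bW$ is continuous, define the phase by
\be\label{shift}
\dot\xi=\ell\big(w(\cdot+ct+\xi,t)-\bW\big),\qquad\xi(0)=0 .
\ee
The kernel of $\ell$ is compactly supported and $BV$. So the righthand side is bounded and Lipschitz
in $\xi$, and \eqref{shift} has a global solution. In this case we set
$$
\bar g=\frac1N\int\chi n,\qquad \phi(y)=\int_{-\infty}^y\chi\,(n-\bar g|H'|),\qquad
\cN=-\frac\delta2\int_J\frac{\phi\,m}{|\bar r|};
$$
note that $\phi$ is supported in the interior of $J$. If $\bW$ is discontinuous, we set
$$
\cM=\int_{-L}^0\vartheta(y+L)\,n\,dy,\qquad\cN=-\frac{\cM^2}{2N}.
$$

\begin{lemma}\label{l:near}
Fix $\delta$ small and then $k$ large. There is $\theta>0$ such that, for all large $L$,
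\be\label{near}
\dot\cN-\frac12\int_{-L}^L\cQ_\rho(g)-\dot\xi\ell+\mathcal B
\le-\theta\Big(\int_{-L}^Le^{\gamma|y|}|v|^2+b^2\Big)+C\int_J(|v|^3+b|v|^2).
\ee
Moreover, for fixed $L$, $\int_{-L}^Le^{\gamma|y|}\cH+\cN\simeq|v|^2_{L^2(-L,L)}$ whenever the latter
is small.
\end{lemma}

\begin{proof}
Put $G^2=\int_{I_L}|\rho|g_2^2$ and $Y^2=\int_{I_L}|\rho|(g_1-g_2)^2$. Once $\delta,k$ are fixed,
$|\rho||g|^2\simeq e^{\gamma|y|}|v|^2$ on $\R$. In view of Lemma \ref{l:weights}(b) outside $I$, it
suffices for \eqref{near} to gain $G^2+Y^2+b^2$. In the calculations that follow, $C$ and $\theta$
are independent of $\delta,k,L$.

({\it Continuous profiles.}) Let $\hat g=n/|H'|$. On $J$, equations \eqref{veq} and \eqref{ode} give
\begin{gather*}
n_t+(m-\dot\xi n)_y=\dot\xi H',\\
m_t+|\bar r|\,\hat g_y=\big((2P+\dot\xi)m+O(|v|^2)\big)_y-2Um/H+O(|v|^2).
\end{gather*}
The map $n\mapsto\phi$ annihilates $H'$ and gains one derivative, so
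$|\phi_t|_{L^2}\le C|m-\dot\xi n|_{L^2(J)}$. Since $\int\hat g\phi_y=\int\chi|H'|\hat g^2-N\bar g^2$,
integration by parts gives
$$
\frac2\delta\dot\cN\le-\int\chi|H'|\hat g^2+N\bar g^2+C|m|_{L^2(J)}|v|_{L^2(J)}
+C\int_J(|v|^3+b|v|^2).
$$
Now $n=\rho\cdot g$, $m=\sum\lambda_i\rho_ig_i$, and $\sum\lambda_i\bar\rho_i=0$. By
Lemma \ref{l:weights}(c), both $m$ and $\hat g-g_2$ are therefore $O(Y+\delta G)$ in $L^2(J)$.
Likewise
$$
N\bar g=\ell+\int_{I_L}(\chi-1)|H'|g_2+O(Y+\delta G),
$$
so that $N\bar g^2\le\frac14G^2+C(\ell^2+Y^2+\delta^2G^2)$ by \eqref{chi}. We add
Lemma \ref{l:weights}(b) and use $\dot\xi=\ell$. The terms containing $\chi$ cancel to leading order,
and apart from the cubic terms there remains
$$
-\theta Y^2-\tfrac38\delta G^2-\ell^2+C\delta(GY+Y^2+\delta G^2+\ell^2).
$$
This is negative definite for $\delta$ small. Finally, $|\cN|\le C\delta|v|^2_{L^2(J)}$, while
$\cH\ge\theta|v|^2$ on $J$ uniformly in $\delta$. This gives the last assertion.

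({\it Discontinuous profiles.}) On $\cG$, the jump condition for $h$ reads
$$
m^--(\sigma-c)n^-=(\sigma-c)(H_*-H_R)+m^+-(\sigma-c)n^+ .
$$
Also $\int_{-L}^0\vartheta(y+L)H'=H_*-H_L+o(1)$ as $L\to\infty$. Hence \eqref{side}, with
$\psi=\pm1$, gives
$$
\dot\cM=-N\dot\xi+O(b_+)+o(1)(b+G+Y).
$$
By Lemma \ref{l:weights}(c),
$$
\int_I|\rho|\le H_L-H_*+C\delta<N,\qquad|\cM|\le C(G+Y),\qquad|\cM-\ell|\le(C\delta+o(1))(G+Y).
$$
Therefore
$$
\dot\cN-\dot\xi\ell\le C(\delta b+b_+)(G+Y)+o(1)(b+G+Y)^2 .
$$
On the other hand, $\int_{I_L}\cQ_\rho\ge\theta\delta(G+Y)^2$. With \eqref{Bneg}, we obtain
\eqref{near} on choosing $\delta$ small, then $k$ large, then $L$ large.

For the last assertion, split $\cM$ according to whether $|v|\le\delta'$ or not. On the first set,
$e^{\gamma|y|}\cH=\frac12(1+O(\delta'))\sum z_i^2/\rho_i$. The square of the corresponding part of
$\cM$ is at most $\int_I|\rho|$ times the integral of $\sum z_i^2/\rho_i$ over that set. The other
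part of $\cM$ is at most $|v|_{L^2(-L,L)}^2/\delta'$ in size. Since $\int_I|\rho|<N$, the assertion
follows by taking $\delta'$ small and then $|v|_{L^2(-L,L)}$ small.
\end{proof}

Integrating \eqref{id} against $e^{-a|y|}$, using \eqref{taylor} and \eqref{Bneg}, and letting
$a\to0$, we obtain the rough bound
\be\label{rough}
|v(t)|^2_{L^2}+\mu(\R\times[t',t))\le Ce^{C(t-t')}|v(t')|^2_{L^2}
\ee
for $t'=0$ and a.e.\ $t'<t$. In particular $v(t)\in L^2$ and $\mu$ is finite on finite time intervals,
which justifies the integrations over $\R$ below.

\section{Interaction estimate}\label{s:int}
In this section $\varpi(y,t)>0$ is a bounded weight with $|\varpi_y|\le\gamma\varpi$ and
$|\varpi_t|\le\varpi$, and $|v|_\varpi^2:=\int\varpi|v|^2$. Suppose that
$$
\partial_t\cH_i+\partial_y\hat\cJ_i=\Sigma_i,\qquad\hat\cJ_i=\cJ_i-\dot\xi\cH_i,\qquad i=1,2.
$$
Let $K(y)=e^{-y}1_{y>0}$, so that $K'=\delta_{y=0}-K$. Then
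\be\label{two}
\begin{aligned}
\frac d{dt}\int\varpi\,(K*\cH_1)\,\cH_2={}&\int\varpi\,(\cH_1\cJ_2-\cH_2\cJ_1)
+\int\varpi\,\cH_2\,K*(\hat\cJ_1+\Sigma_1)\\
&+\int(K*\cH_1)\big(\varpi\Sigma_2+(\varpi_y-\varpi)\hat\cJ_2+\varpi_t\cH_2\big).
\end{aligned}
\ee
When the $\Sigma_i$ are measures, we extend $\cH_i$ to $t<0$ by its initial value and
$\hat\cJ_i,\Sigma_i$ by zero, and apply \eqref{two} to mollifications in $(y,t)$. The terms
containing $\Sigma_i$ are estimated before passing to the limit, and the others converge strongly.

\begin{proposition}\label{p:int}
For each $\delta'>0$ there are $C$, independent of $\varpi$, and a functional $\mathcal I_\varpi$
with the following property. As long as $|v|_{L^2}\le\eps_1\le1$, we have
$|\mathcal I_\varpi|\le C\eps_1|v|^2_\varpi$ and
$$
\int\varpi|v|^3\le\frac d{dt}\mathcal I_\varpi+(\delta'+Cb^2)|v|^2_\varpi
+C\eps_1\Big(|v|^2_\varpi+\varpi(0,t)b^2+\int\varpi\,d\mu\Big).
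$$
\end{proposition}

\begin{proof}
({\it Two determinants.}) Let $\tilde u=u-U$. First take the relative momentum and energy,
$$
\cH_1=h\tilde u,\qquad\cH_2=\tfrac12h\tilde u^2+\frac{n^2}{2F^2}.
$$
Their fluxes are $\cJ_1=h\tilde u^2+n(h+H)/(2F^2)-P\cH_1$ and
$\cJ_2=\frac12h\tilde u^3+h\tilde un/F^2-P\cH_2$. Thus
$$
\Delta_0:=\cH_1\cJ_2-\cH_2\cJ_1=\frac{n\,(h+H)}{4F^2}\Big(h\tilde u^2-\frac{n^2}{F^2}\Big).
$$
Next take the pairs generated by $\psi_1=\operatorname{dist}(\zeta,[U-2S,U+2S])^4$ and by
$\zeta\psi_1$. They coincide with their relative pairs. Since
$j_\psi=\frac12(\eta_{\zeta\psi}+u\eta_\psi)$, their determinant is
$$
\Delta_1=\tfrac12\big(\eta_{\psi_1}\eta_{\zeta^2\psi_1}-\eta_{\zeta\psi_1}^2\big).
$$
By the Cauchy--Schwarz inequality $\Delta_1\ge0$, with equality only if $h=0$ or
$|\tilde u|\le2(S-s)$. In either case, if $v\ne0$, then $n<0$ and
$$
h\tilde u^2\le4h(\sqrt H-\sqrt h)^2/F^2<n^2/F^2 .
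$$
So \emph{$\Delta_0>0$ wherever $\Delta_1=0$ and $v\neq0$}.

Regard $\Delta_0,\Delta_1$ as continuous functions of $(w,\bW)$ on the product of $\cK$ with the
closure of the range of $\bW$. Choose $A_0>0$ so that $A_0\Delta_0>|v|^3$ on the compact set
$\{\Delta_1=0,\ |v|\ge\delta'/2\}$. Then $\frac12\delta'|v|^2-|v|^3+A_0\Delta_0$ is positive on
$\{\Delta_1=0,\ v\ne0\}$. It is also nonnegative near $v=0$, because $\Delta_0=O(|v|^3)$. By
compactness, for $A_1$ large,
\be\label{point}
|v|^3\le\tfrac12\delta'|v|^2+A_0\Delta_0+A_1\Delta_1\quad\text{for all }w\in\cK .
\ee

({\it Error terms.}) Let $\mathcal I_\varpi$ be the combination, with coefficients $A_0,A_1$, of the
two corresponding functionals in \eqref{two}. For both, $|\cH_i|+|\hat\cJ_i|\le C|v|^i$. By
\eqref{veq} and Lemma \ref{l:id},
$$
|\Sigma_1|\le C\big(|v|+b|H'|+b\,\delta_{y=0}+\mu\big),\qquad
|\Sigma_2|\le C\big(|v|^2+b|H'||v|+b^2\delta_{y=0}+\mu\big).
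$$
We have $K*|v|\le\eps_1$ pointwise. Since $\varpi(y)\le e^{\gamma|y-y'|}\varpi(y')$, we also have
$$
\int\varpi|v|^2\,K*\mu\le\eps_1^2\int\varpi\,d\mu,\qquad
b\int\varpi|H'||v|\le|v|_\varpi^2+C\varpi(0,t)b^2 .
$$
So the last two integrals in \eqref{two} are bounded by
$Cb|v|^2_\varpi+C\eps_1(|v|_\varpi^2+\varpi(0,t)b^2+\int\varpi\,d\mu)$. We conclude by \eqref{point}
and $Cb\le\frac12\delta'+C'b^2$.
\end{proof}

\section{Nonlinear stability}\label{s:stab}
Let $\Omega(x)=e^{\gamma x}$ for $x\le0$ and $\Omega(x)=2-e^{-\gamma x}$ for $x\ge0$. Given a function
$R(t)\ge L$ with $-c_0\le\dot R\le0$, where $c_0\le\min(1,|c_\pm|)$ is small, define
$$
\omega=\Omega(|y|-R(t)),\qquad\hat\omega=\Omega'(|y|-R(t)).
$$
Both weights satisfy the hypotheses of Section \ref{s:int}, and
\be\label{om}
\hat\omega\le\gamma\omega,\qquad\omega\le e^{\gamma(|y|-R)},\qquad
\omega\le2\gamma^{-1}e^{\gamma|y|}\hat\omega .
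\ee
The first two are equalities for $|y|\le L$. Set
$$
E=|v|_\omega^2,\qquad D_0=|v|_{\hat\omega}^2+e^{-\gamma R}b^2,\qquad
D=D_0+\int\omega\tilde r^2+\int\omega\,d\mu .
$$

\begin{proposition}\label{p:energy}
There are $L,c_0,\eps_1$ and a functional $\cF$ such that, as long as $|v|_{L^2}\le\eps_1$,
\be\label{energy}
\cF\simeq E,\qquad\frac{d\cF}{dt}+\theta D\le Cb^2\cF .
\ee
All constants are independent of $R(\cdot)$.
\end{proposition}

\begin{proof}
Let $\mathcal E=\int\omega\cH+e^{-\gamma R}\cN$, so that $\mathcal E\simeq E$ by Lemma \ref{l:near}.
By \eqref{id},
$$
\frac d{dt}\int\omega\cH\le\int(\omega\cP+\omega_y\cJ)-\dot\xi\int(\omega\cH_y+\omega_y\cH)
+e^{-\gamma R}\mathcal B+\int\omega_t\cH-\theta\int\omega\,d\mu .
$$

({\it Far field.}) For $\pm y\ge L$ we have $\psi=k_\pm\psi_*$. We take $\gamma$ small compared with the
constants in \eqref{far1}--\eqref{far2}. Lemma \ref{l:id} and \eqref{om} then give, for $L$ large,
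$$
\omega\cP+\omega_y\cJ\le k_\pm\big(-\theta\omega\tilde r^2-\theta\hat\omega|v|^2+C\hat\omega|v|^3\big).
$$

({\it Near field.}) For $|y|\le L$, apply Lemma \ref{l:id} to the generator $e^{\gamma|y|}\psi$. By
\eqref{real}, for any $\delta'>0$,
$$
\omega\cP+\omega_y\cJ\le-\tfrac12e^{-\gamma R}\cQ_\rho(g)+\hat\omega\big(\delta'|v|^2+C_{\delta'}|v|^3\big).
$$

({\it Shift.}) By \eqref{real}, $-d^2\eta_\psi(\bW)(\bW',v)=e^{-\gamma|y|}\bar\rho\cdot g$ on $I$. So by
Lemma \ref{l:id} and \eqref{om}, the term containing $\dot\xi$ is at most
$$
-e^{-\gamma R}\dot\xi\ell+Cb\int_{|y|>L}\omega|H'||v|+Cb|v|_{\hat\omega}^2 .
$$
By \eqref{om} and the Cauchy--Schwarz inequality, the middle term is at most
$Ce^{-(\gamma_0-\gamma)L}D_0$, with $C$ independent of $L$.

The terms containing $\dot R$, including the one from $e^{-\gamma R}\cN$, are
$O(c_0)|v|^2_{\hat\omega}$. We now add $e^{-\gamma R}$ times \eqref{near}, fix $L$ large, and then take
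$c_0,\delta'$ small. This gives
$$
\frac{d\mathcal E}{dt}+\theta D\le C_1\int\hat\omega|v|^3+Cb^2E .
$$
Set $\cF=\mathcal E-C_1\mathcal I_{\hat\omega}$, where Proposition \ref{p:int} is applied with a
parameter much smaller than $\theta/C_1$. For $\eps_1$ small, we obtain \eqref{energy}.
\end{proof}

\begin{proof}[Proof of \eqref{main1}]
First take $R\equiv L$, so that $E\simeq|v|^2_{L^2}$. For $\eps_1$ small, the righthand side of
\eqref{energy} is absorbed by $\theta e^{-\gamma L}b^2$. Thus, for $t'=0$ and a.e.\ $t'<t$,
\be\label{stab}
|v(t)|_{L^2}^2+\int_{t'}^tb^2\le C|v(t')|_{L^2}^2
\ee
as long as $|v|_{L^2}\le\eps_1$. If $\eps_0\ll\eps_1$, then \eqref{stab} and \eqref{rough} propagate the
latter bound from one unit time interval to the next. So it holds for all time.

Next fix $T$ and take $R(t)=L+c_0(T-t)$ on $[0,T]$. By \eqref{energy}, \eqref{stab}, and Gronwall's
inequality,
\be\label{tail}
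E(T)+\int_0^TD_0\le CE(0).
\ee
Now $E(T)\simeq|v(T)|^2_{L^2}$, while $\omega(y,0)\le2\min(1,e^{\gamma(|y|-c_0T)})$. Splitting $E(0)$ at
$|y|=c_0T/2$ gives the bound on $v$ in \eqref{main1}. The bound on $\dot\xi$ then follows from
\eqref{stab}, for a.e.\ time and hence by continuity for all time.
\end{proof}

\section{Decay rates and phase estimates}\label{s:decay}
We now assume also that $|v_0|_{L^1}\le\eps_0$, and put $\tau_i=|\omega(\cdot,0)^{1/2}v_0|_{L^i}$,
$i=1,2$. The following damping estimate slaves the $L^2$ norm to low frequencies. It uses a
compensating functional of Kawashima type \cite{SK}.

\begin{lemma}\label{l:damp}
For $\eps_0$ small, there are $\varkappa\in C_c^\infty(-1,1)$ and a functional $\mathcal A$, with
$|\mathcal A|\le CE$, such that
$$
\theta E\le\frac{d\mathcal A}{dt}+C\big(D+b^2E+|\varkappa*v|_\omega^2\big).
$$
\end{lemma}

\begin{proof}
Apply \eqref{two}, with $\varpi=\omega$, to the two components of \eqref{veq}. The determinant is
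$$
\frac{(h+H)n^2}{2F^2}-hH(u-U)^2 .
$$
At $W_\pm$, its quadratic part on $\ker dr$ is $H_\pm(F^{-2}-\frac14)n^2$, which is positive definite.
So the determinant is at least $\theta|v|^2-C(\tilde r^2+|v|^3+e^{-\gamma_0|y|}|v|^2)$. The error terms
in \eqref{two} containing $\dot\xi\,\partial_y\bW$ are at most
$Cb\int\omega e^{-\gamma_0|y|}|v|\le CD_0$. Since $\cH_1=n$ and $\hat\cJ_1=m-\dot\xi n$ are linear in
$v$, with coefficients independent of $y$, the others are at most $C|K*v|_\omega E^{1/2}$. For any
$\delta'>0$, a sufficiently concentrated mollifier $\varkappa$ satisfies
$|e^{\gamma|y|}(K-K*\varkappa)|_{L^1}\le\delta'$, whence
$|K*v|_\omega\le\delta'E^{1/2}+C|\varkappa*v|_\omega$. The cubic term is removed by
Proposition \ref{p:int} with $\varpi=\omega$.
\end{proof}

\begin{lemma}\label{l:low}
For $c_0$ small,
$$
|\varkappa*v|_\omega(t)\le C\mathcal L(t)+CD_0(t)^{1/2}+C\int_0^te^{-\theta(t-t')}D_0(t')^{1/2}\,dt',
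$$
where
$$
\mathcal L(t):=(1+t)^{-1/4}\tau_1+\int_0^t(1+t-t')^{-3/4}|v(t')|_{L^2}E(t')^{1/2}\,dt' .
$$
\end{lemma}

\begin{proof}
Let $\tilde v_\pm=\vartheta(\pm y-1)v$. The remainder $v-\tilde v_+-\tilde v_-$ is supported in $[-2,2]$
and contributes $CD_0^{1/2}$. By \eqref{veq},
\be\label{cc}
\partial_t\tilde v_\pm+(df(W_\pm)-c-\dot\xi)\partial_y\tilde v_\pm-e_2\,dr(W_\pm)\tilde v_\pm
=e_2(G_0+\partial_yG_1)+B_0+\partial_yB_1,
\ee
where $|G_i|\le C|v|^2$, $|B_i|\le Ce^{-\gamma_0|y|}(|v|+b)$, and all terms are supported in
$\pm y\ge1$.

Let $\mathcal S(t)$ be the semigroup of the lefthand side with $\dot\xi=0$. This system is symmetrized
by $d^2\eta_*(W_\pm)$, with symmetric dissipative source, and $\ker dr$ contains no eigenvector of $df$.
By \cite{SK}, its symbol at frequency $\mathsf k$ is $O(e^{-\theta t\mathsf k^2/(1+\mathsf k^2)})$. At
$\mathsf k=0$ the eigenvalue $0$ is simple, and its projection annihilates $e_2$. So for small
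$\mathsf k$ the symbol applied to $e_2$ is $O(|\mathsf k|e^{-\theta t\mathsf k^2}+e^{-\theta t})$. By
Plancherel's theorem, for $i=0,1$,
\be\label{S1}
|\varkappa*\mathcal S(t)G|_{L^2}\le C(1+t)^{-1/4}|G|_{L^1},\qquad
|\varkappa*\mathcal S(t)e_2\partial_y^iG|_{L^2}\le C(1+t)^{-3/4}|G|_{L^1}.
\ee
Further, apply \eqref{linid} on the whole line with $\rho=e^{\mp\gamma y}(2-F,2+F)$. The computation
giving \eqref{far3} shows that
\be\label{S2}
|e^{\pm\gamma y/2}\mathcal S(t)G|_{L^2}\le Ce^{-\theta t}|e^{\pm\gamma y/2}G|_{L^2}.
\ee

The propagator of \eqref{cc} from $t'$ to $t$ is $\mathcal S(t-t')$ followed by a translation of length
$|\xi(t)-\xi(t')|\le C\eps_0(t-t')^{1/2}$. On $\pm y\ge0$, which contains the support of
$\varkappa*\tilde v_\pm$, we have $\omega\simeq\min(1,e^{\gamma(\pm y-R)})$. In Duhamel's formula, split
the data and the $G_i(t')$ at $\pm y=R(t')$. For the outer parts use $\omega\le2$ and \eqref{S1}. For the
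inner parts, and for the $B_i$, use
$$
\omega(y,t)\le e^{\gamma c_0(t-t')}e^{\gamma(\pm y-R(t'))}
$$
and \eqref{S2}, noting that $\varkappa*\partial_y^i$ maps weighted $L^1$ and $L^2$ into weighted $L^2$.
These contributions decay exponentially in $t-t'$ if $c_0$ is small. It remains to observe that
$|\omega^{1/2}G_i|_{L^1}\le C|v|_{L^2}E^{1/2}$ and $|e^{\gamma(\pm y-R)/2}B_i|_{L^2}\le CD_0^{1/2}$.
\end{proof}

\begin{proof}[Proof of \eqref{main2}]
({\it $v$ bound.}) For $\iota>0$ small, $\cF_1=\cF-\iota\mathcal A\simeq E$ satisfies
$$
\dot\cF_1+\theta\iota\cF_1+\theta D_0\le Cb^2\cF_1+C\iota|\varkappa*v|^2_\omega .
$$
Insert Lemma \ref{l:low}, multiply by $\exp(\theta\iota t-C\int_0^tb^2)$, and integrate. For $\iota$
small, the terms in $D_0$ on the right are absorbed by the one on the left. Fixing such an $\iota$, we
obtain
\be\label{Eint}
E(t)\le Ce^{-\theta t}\tau_2^2+C\int_0^te^{-\theta(t-t')}\mathcal L(t')^2\,dt' .
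\ee
We will use the elementary bound
$$
\int_0^t(1+t-t')^{-3/4}(1+t')^{-1/4-a}\,dt'\le C(1+t)^{-a},\qquad a=\tfrac14,\tfrac12 .
$$

First let $R\equiv L$ and $Z(t)=\sup_{t'\le t}(1+t')^{1/4}|v(t')|_{L^2}$. Then \eqref{Eint} gives
$Z\le C\eps_0+CZ^2$. By \eqref{stab}, $Z$ can jump by at most a fixed factor, so $Z\le C\eps_0$ for all
time. Next let $R=L+c_0(T-t)$, and let $Z_T$ be the supremum over $[0,T]$ of $E^{1/2}$ divided by
$(1+t)^{-1/4}\tau_1+(1+t)^{-1/2}\tau_2$. Now \eqref{Eint} gives $Z_T\le C+C\eps_0Z_T$, whence
\be\label{Edec}
E(t)^{1/2}\le C(1+t)^{-1/4}\tau_1+C(1+t)^{-1/2}\tau_2,\qquad0\le t\le T .
\ee
Since $\tau_1+(1+T)^{-1/4}\tau_2\le C\tau(T)$, the case $t=T$ is the first estimate in \eqref{main2}.

({\it Phase bound.}) Keep this choice of $R$. Set $\Lambda=(1+T)^{1/2}$ and
$$
\varphi_\pm(y,t)=\vartheta\Big(\pm\frac{y+\xi(t)-\xi(T)+c_\pm(T-t)}{\Lambda}-1\Big),\qquad
\varphi=1-\varphi_+-\varphi_- .
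$$
Since $|\xi(t)-\xi(T)|\le\Lambda/2$, the support of $\varphi_\pm$ lies in
$\{\pm y\ge c_0(T-t)+\Lambda/2\}$, where $\omega\simeq1$. Testing the first component of \eqref{veq}
against $\varphi$, which has compact support, gives
\be\label{mass}
\frac d{dt}\int\varphi n=-N\dot\xi-\sum_\pm\dot\xi\int\varphi_\pm H'
-\sum_\pm\int\partial_y\varphi_\pm\,(m-c_\pm n).
\ee
On $\pm y>0$,
$$
m-c_\pm n=-\tfrac12\sqrt{H_\pm}\,\tilde r+O(|v|^2+e^{-\gamma_0|y|}|v|).
$$
We substitute $\tilde r=\partial_tv_2+\partial_yO(|v|)-\dot\xi Q'$ from \eqref{veq} and integrate by parts
in $y$ and $t$. The time integral of the two sums in \eqref{mass} is then bounded by a constant times
$$
\Lambda^{-1/2}\big(E(0)^{1/2}+E(T)^{1/2}\big)
+\int_0^T\big(\Lambda^{-3/2}+\Lambda^{-1}|v|_{L^2}\big)E^{1/2}\,dt
+e^{-\gamma_0\Lambda/2}\int_0^Te^{-\gamma_0c_0(T-t)}b\,dt .
$$
By \eqref{Edec}, \eqref{tail}, and $Z\le C\eps_0$, this is $O(\tau_1+\Lambda^{-1/2}\tau_2)$. At $t=T$,
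$|\int\varphi n|\le C\Lambda^{1/2}|v(T)|_{L^2}$ obeys the same bound. At $t=0$,
$\int\varphi n=N\xi_\infty+O(\tau_1)$. Integrating \eqref{mass} over $[0,T]$ therefore yields
$|\xi(T)-\xi_\infty|\le C\tau(T)$.
\end{proof}

\section{Global existence}\label{s:exist}
The following proposition completes the proof of Theorem \ref{main}.

\begin{proposition}\label{p:exist}
For every measurable $w_0$ with values in $\cK$ there is a global entropy solution. If $\bW$ is
discontinuous, the solution can be chosen to have a front.
\end{proposition}

We use two known facts about isentropic gas dynamics with adiabatic exponent $2$. First, $\cK$ is
convex in $(h,q)$ and invariant for the Riemann problem, whose solutions satisfy the homogeneous
inequalities \eqref{ent} \cite{LPT,LPS}. Second, a sequence with values in $\cK$ has an a.e.\ convergent
subsequence, in the variables $(h,q)$, if $\partial_t\eta_\psi+\partial_xj_\psi$ is precompact in
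$H^{-1}_{loc}$ for each $\psi\in C^2$ \cite{LPS}. The construction is the fractional step Godunov
scheme of Ding, Chen, and Luo \cite{DCL}, except that the mesh moves with the front.

\begin{proof}
We treat the discontinuous case; in the others one uses a fixed mesh.

({\it The scheme.}) Let $\Delta t=\Delta x/(4\sigma_1)$ and $t_i=i\Delta t$. At time $t_i$, suppose given
a point $X^\Delta(t_i)$ and a function $w^i$ with values in $\cK$, constant on the cells of the mesh
$X^\Delta(t_i)+\Delta x\,\mathbb Z$. We start from $X^\Delta(0)=0$ and the cell averages of $w_0$. On
$[t_i,t_{i+1})$, let $w^\Delta$ solve the homogeneous Riemann problems, and continue $X^\Delta$ along a
ray as follows. Let $w_r$ be the state to the right of $X^\Delta(t_i)$. If $|w_r-W_R|\le d_0$ and the
fan contains a $2$-shock of speed at least $\sigma_0$, follow that shock. Otherwise use the speed
$V(w_r)$, which exceeds all speeds in the fan. In both cases the traces and the speed form a triple in
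$\cG$.

At $t_{i+1}$, replace $w^\Delta$ by its averages $\hat w$ on the new mesh. Then solve $\dot h=0$,
$\dot q=r$ for time $\Delta t$ to obtain $w^{i+1}$, with $u=0$ in dry cells. Denote this ODE solution,
placed on $[t_{i+1},t_{i+2})$, by $\tilde w^\Delta$. The ODE moves $u$ monotonically toward $Fs$. Since
$s\le M$ on $\cK$ and $F<2$, the state $(h,Fs)$ lies in $\cK$. Hence all steps preserve $\cK$.

({\it Compactness.}) Apart from the dissipation at shocks, the entropy production consists of the jumps
at the times $t_i$:
\be\label{jump}
\int_{t_i}^{t_{i+1}}(r\,\partial_q\eta_\psi)(\tilde w^\Delta)\,dt
-\eta_\psi(w^\Delta|\hat w)-d\eta_\psi(\hat w)(w^\Delta-\hat w),
\ee
with $w^\Delta$ evaluated at $t_i^-$. The first term is $O(\Delta t)$, and the last is bounded and has
mean zero on each cell. Take $\psi=\zeta^2/2$ and test with a smooth cutoff. This gives local bounds,
uniform in $\Delta x$, on the shock dissipation and on $\sum_i\int\eta_\psi(w^\Delta|\hat w)\,dx$, and
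hence on $\sum_i\int|w^\Delta-\hat w|^2dx$. The same bounds follow for every $\psi\in C^2$, since
$C\zeta^2\pm\psi$ is convex.

Tested against a compactly supported function of class $C^a$, $\frac12<a<1$, the last terms in
\eqref{jump} therefore sum to $O(\Delta x^{a-1/2})$. So the entropy production is precompact in
$W^{-1,p}_{loc}$ for some $p>1$. It is also bounded in $W^{-1,\infty}$, hence precompact in
$H^{-1}_{loc}$ by interpolation. Along a subsequence, $w^\Delta\to w$ a.e.\ and $X^\Delta\to X$ locally
uniformly. Throughout each time step, $w^\Delta=w^i$ on the middle half of every cell. It follows that
$\tilde w^\Delta\to w$ in $L^1_{loc}$ as well.

({\it Passage to the limit.}) Along a further subsequence, the triples along $X^\Delta$ generate a Young
measure on $\cG$, with $\dot X=\langle\sigma\rangle$. The velocities of $\tilde w^\Delta$ generate a Young
measure that is the Dirac mass at $q/h$ where $h>0$; on $\{h=0\}$ it supplies the average in
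Definition \ref{d:sol}. No averaging cell straddles $X^\Delta$. So, for convex $\psi\in C^2$,
\eqref{jump} shows that $w^\Delta$ satisfies both inequalities \eqref{side}, with source evaluated at
$\tilde w^\Delta$, up to errors tending to zero in distributions. In the limit we obtain \eqref{side},
which extends to convex $\psi\in C^1$ by approximation. Every triple in $\cG$ is trivial or a Lax shock,
so the sum of the two inequalities gives \eqref{ent}.
\end{proof}

\end{document}
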